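# Higher Du Bois singularities from a single prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if the special fiber of a flat scheme over a $p$-adic discrete valuation ring is a $k$-$F$-injective local complete intersection, then the generic fiber is $k$-Du Bois nearby. The prime and the ramification are arbitrary, and the singularities need not be isolated. The proof bounds the $p$-adic loss under iteration of the Frobenius on local prismatic cohomology.

For hypersurfaces, we give a Fedder-type criterion in terms of divided powers. As applications, we obtain a lower bound for the minimal exponent which is valid at every prime, and we answer a question of Kawakami and Witaszek on Frobenius liftable singularities.

## 1. Introduction

We first recall the problem and state the results. We then outline the proof and fix the notation.

### 1.1. Background and main results

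A local complete intersection (lci) variety $Z$ in characteristic $0$ is *$k$-Du Bois* if the maps $\Omega^i_Z\to\underline\Omega^i_Z$ to the graded pieces of the Du Bois complex are equivalences for $0\le i\le k$. A singular hypersurface is $k$-Du Bois if and only if its minimal exponent $\widetilde\alpha$ is at least $k+1$ [MOPW, JKSY].

For $k=0$, the counterpart in characteristic $p$ is $F$-injectivity. Schwede [Sch] proved that a variety with a dense set of $F$-injective reductions is Du Bois. Kawakami and Witaszek [KW1] introduced *$k$-$F$-injectivity* (Definition 2.2), replacing the Frobenius by the inverse Cartier operator. They extended Schwede's theorem to isolated singularities for all $k$, and announced a treatment of the non-isolated case. See [KW2] for higher rational singularities and [MW] for hypersurfaces.

These comparisons reduce a resolution of singularities modulo $p$. They therefore apply only outside a finite set of primes which depends on the resolution, and a computation at a given prime certifies nothing in characteristic $0$. For $k=0$, this defect has been removed by perfectoid methods. One $F$-rational reduction forces rational singularities [MS], and one $F$-injective lci reduction forces Du Bois singularities [BMP+]. To our knowledge, the corresponding problem was open for every $k\ge1$, even for isolated hypersurface singularities. We settle it for local complete intersections.

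Throughout, $V$ is a complete discrete valuation ring with fraction field $K$ of characteristic $0$ and perfect residue field $\kappa$ of characteristic $p$.

**Theorem A** (Theorem 4.3). *Let $X$ be a flat $V$-scheme of finite type and $x\in X_\kappa$ a closed point. If $X_\kappa$ is lci and $k$-$F$-injective at $x$, then $x$ has an open neighborhood $U\subseteq X$ such that $U_K$ is $k$-Du Bois.*

In particular, an lci variety with a dense set of $k$-$F$-injective reductions is $k$-Du Bois, whether or not its singularities are isolated (Corollary 4.4).

The proof needs only a consequence of $k$-$F$-injectivity, which we call *$k$-transversality* (Definition 2.3). For hypersurfaces this condition is explicit. Let $f\in V[x_1,\dots,x_n]$ lie in $(x_1,\dots,x_n)^2$. Modulo $(x_1^p,\dots,x_n^p)$, the divided power $f^N/N!$ has coefficients in $V$. Its reduction
$$f^{[N]}\in\kappa[x_1,\dots,x_n]/(x_1^p,\dots,x_n^p)$$
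depends only on the reduction of $f$.

**Theorem B** (Proposition 2.6 and Theorem 5.1). *Suppose that the reduction of $f$ is nonzero.*

1. *The special fiber of $\{f=0\}$ is $k$-transversal at the origin if and only if $f^{[(k+1)(p-1)]}\ne0$.*
2. *If $f^{[N]}\neq0$, then $\widetilde\alpha_0(f)\ge N/(p-1)$.*

For $k=0$, part (1) is Fedder's criterion [Fed]. The bound in (2) is attained by $x_1^m+\dots+x_n^m$ when $m\ge2$ and $p\equiv1\pmod m$.

Kawakami and Witaszek classified the rational isolated hypersurface singularities of dimension $\ge3$ whose reductions are Frobenius liftable for infinitely many primes [KW1, Thm B]. They ask, after that theorem, whether the classification holds in a fixed characteristic. It does, and no rationality hypothesis is needed.

**Theorem C** (Theorem 5.3). *Over an algebraically closed field of characteristic $p$, a Frobenius liftable isolated hypersurface singularity of dimension $d\ge3$ is a three-dimensional ordinary double point.*

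We do not treat singularities which are not lci, and we prove no converse to Theorem A.

### 1.2. Main techniques

The strategy of [KW1] is to iterate the inverse Cartier operator, and to factor the resulting map through the Du Bois complex. At an arbitrary prime, we iterate instead the Frobenius on prismatic cohomology. Its colimit is the perfectoidization, which satisfies proper descent and therefore receives a map from the Du Bois complexes. For $k=0$, perfectoidization is used in this way in [BMP+].

For $k\ge1$ there is a new difficulty: the Frobenius is divisible on the relevant classes, so it lowers their order of $p$-power torsion. We measure this loss with the Nygaard filtration. If the conjugate and Hodge filtrations of the special fiber are transversal up to level $k$, then the $e$-th Frobenius lowers the order by at most $(k+1)/p^e$, and it preserves the class of elements to which the estimate applies. The total loss is at most $(k+1)/(p-1)$, which disappears after inverting $p$.

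Transversality of these two filtrations is the classical description of ordinarity, used here on local cohomology. To compute it for a hypersurface, we use the identification of derived de Rham cohomology with a PD-envelope, compatibly with both filtrations [Bha, Mao].

### 1.3. Structure of the article

Section 2 takes place in characteristic $p$, and concerns transversality and its computation for hypersurfaces. Section 3 contains the prismatic estimate. Section 4 passes to the generic fiber, and Section 5 gives the applications.

### 1.4. Notation and terminology

Complexes are graded cohomologically, and tensor products of complexes are derived. We write $L^i_{B/A}$ for the $i$-th derived exterior power of the cotangent complex.

Derived de Rham cohomology $\mathrm{dR}$ is never Hodge-completed. It carries the decreasing Hodge filtration $\mathrm{Fil}_H^\bullet$. In characteristic $p$ it also carries the increasing, exhaustive conjugate filtration $\mathrm{Fil}_\bullet$. These are left Kan extended from the stupid and the canonical truncations of de Rham complexes of polynomial algebras. Their $i$-th graded pieces are $L^i[-i]$ and its Frobenius twist, respectively.

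For a Zariski sheaf of complexes $\mathcal F$ on an affine scheme $X$ and a closed point $x$, we write $R\Gamma_x(\mathcal F)$ for the fiber of $\mathcal F(X)\to\mathcal F(X\smallsetminus x)$. The valuation $v$ is normalized by $v(p)=1$.

## 2. Conjugate and Hodge filtrations on local cohomology

In this section, we compare $k$-$F$-injectivity with a condition on derived de Rham cohomology, and then compute that condition for hypersurfaces. We fix an lci $\kappa$-algebra $R_0$ of finite type and pure dimension $d$, and a closed point $x$ of its spectrum. We abbreviate $\mathrm{dR}=\mathrm{dR}_{R_0/\kappa}$ and $L^i=L^i_{R_0/\kappa}$.

### 2.1. Transversality

**Lemma 2.1.** *Let $c$ be the codimension of the singular locus.*

1. *We have $R\Gamma_x(L^i[-i])\in D^{\ge d}$.*
2. *If $c\ge i$, then $L^i\simeq\Omega^i$. If $c\ge i+2$, then $\Omega^i$ is reflexive.*
3. *If $R_0$ is normal and $\Omega^i$ is reflexive for all $i\le k$, then $c\ge k+2$.*

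*The same holds over a field of characteristic $0$.*

*Proof.* The cotangent complex is perfect of Tor-amplitude $[-1,0]$, so $L^i$ is perfect of Tor-amplitude $[-i,0]$. Since $R_0$ is Cohen–Macaulay, (1) follows. Part (2) follows from the acyclicity lemma and the Auslander–Buchsbaum formula.

For (3), let $\mathfrak p$ be a singular point of codimension $c$, with residue field $k(\mathfrak p)$. Then $H^{-i}(L^i\otimes k(\mathfrak p))$ is the $i$-th divided power of the nonzero vector space $H^{-1}(L^1\otimes k(\mathfrak p))$. Hence $L^i_{\mathfrak p}$ has projective dimension exactly $i$. If $c\ge i+1$, then $\Omega^i_{\mathfrak p}$ has depth $c-i$, and reflexivity forces $c\ge i+2$. We conclude by induction, starting from $c\ge2$. ∎

By (1), the functor $R\Gamma_x$ takes every step and every quotient of the conjugate filtration, as well as every $\mathrm{dR}/\mathrm{Fil}_H^j$, into $D^{\ge d}$. In particular, the groups $H^d_x(\mathrm{Fil}_j\mathrm{dR})$ form an increasing filtration of $H^d_x(\mathrm{dR})$.

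**Definition 2.2** ([KW1, Def 1.1]). For $k\ge1$, the ring $R_0$ is *$k$-$F$-injective* at $x$ if it is normal near $x$, the modules $\Omega^i$ are reflexive near $x$ for $i\le k$, and the inverse Cartier operator
$$C^{-1}\colon H^j_x(\Omega^i)\longrightarrow H^j_x(F_*\Omega^i/B\Omega^{[i]})$$
is injective for $i\le k$ and $j\le d-i$. Here $B\Omega^{[i]}$ is the reflexive hull of $\mathrm d\Omega^{i-1}$. For $k=0$, the condition is $F$-injectivity.

**Definition 2.3.** The ring $R_0$ is *$k$-transversal* at $x$ if the following map is injective:
$$H^d_x(\mathrm{Fil}_k\mathrm{dR})\longrightarrow H^d_x(\mathrm{dR}/\mathrm{Fil}_H^{k+1}).$$

For $k=0$, this map is the Frobenius on $H^d_x(R_0)$.

**Proposition 2.4.** *If $R_0$ is $k$-$F$-injective at $x$, then it is $k$-transversal at $x$.*

*Proof.* Let $y\in H^d_x(\mathrm{Fil}_k\mathrm{dR})$ be nonzero, and let $i$ be minimal with $y\in H^d_x(\mathrm{Fil}_i\mathrm{dR})$. By Lemma 2.1, we have $L^i\simeq\Omega^i$ near $x$, and the image $y_i\in H^{d-i}_x(\Omega^i)$ of $y$ in the graded piece is nonzero. Consider the composite
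$$\mathrm{Fil}_i\mathrm{dR}\to\mathrm{dR}/\mathrm{Fil}_H^{k+1}\to\mathrm{dR}/\mathrm{Fil}_H^{i+1}\to(F_*\Omega^i/\mathrm d\Omega^{i-1})[-i].$$
The source lies in $D^{\le i}$, with top cohomology $\Omega^i$. The composite therefore factors through the graded piece $\Omega^i[-i]$.

The induced map is $C^{-1}$. This holds by definition for polynomial algebras, and in general by naturality for a surjection from a polynomial algebra. Thus $y$ maps to $C^{-1}(y_i)$, which is nonzero even modulo $B\Omega^{[i]}$. ∎

### 2.2. Hypersurfaces

Let $A=\kappa[x_1,\dots,x_n]$, $\mathfrak n=(x_1,\dots,x_n)$ and $\bar A=A/(x_1^p,\dots,x_n^p)$. Let $f=\sum_ac_ax^a$ be a nonzero element of $\mathfrak n^2$. We define $f^{[N]}\in\bar A$ by
$$\sum_{N}f^{[N]}T^N=\prod_a\ \sum_{j=0}^{p-1}\frac{(c_ax^aT)^j}{j!}.\tag{2.1}$$
By the multinomial formula, this agrees with the definition in the introduction.

**Lemma 2.5.**

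1. *We have $\partial_if^{[N]}=(\partial_if)f^{[N-1]}$ and $f\cdot f^{[N-1]}=Nf^{[N]}$.*
2. *If $f^{[N]}\ne0$, then $f^{[0]},\dots,f^{[N]}$ are linearly independent over $\kappa$.*

*Proof.* For a monomial $g$ of degree at least $2$, both $g^p$ and $g^{p-1}\partial_ig$ vanish in $\bar A$. Each factor of (2.1) therefore behaves as an exponential under $\partial_i$ and $\partial_T$, which gives (1).

Suppose that $M\geq1$ and that $f^{[M]}$ is nonzero, of $\mathfrak n$-adic order $r$. Then $r\ge1$. All exponents in $\bar A$ are less than $p$, so some $\partial_if^{[M]}$ has order $r-1$. By (1), $f^{[M-1]}$ is nonzero of order at most $r-2$. Thus the orders of $f^{[0]},\dots,f^{[N]}$ are distinct. ∎

**Proposition 2.6.** *The ring $R_0=A/f$ is $k$-transversal at the origin $x$ if and only if $f^{[(k+1)(p-1)]}\neq0$.*

*Proof.* Here $d=n-1$. Let $A\langle t\rangle$ be the PD-polynomial algebra, with basis $\gamma_i(t)$. The PD-envelope of $(A,f)$ is $D=A\langle t\rangle/(t-f)$. We use two comparisons, from [Bha, Thm 3.27 and Cor 3.40] and [Mao, §4.3].

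- There is an equivalence $\mathrm{dR}_{R_0/A}\simeq D$. Under it, $\mathrm{Fil}_H^jD$ is spanned over $A$ by the $\gamma_i(t)$ with $i\ge j$, and $\mathrm{Fil}_jD$ is spanned by those with $i<p(j+1)$.
- There is an equivalence $\mathrm{dR}\simeq D\otimes_A\Omega_A^\bullet$, where the connection is given by $\nabla_i=\partial_i+(\partial_if)\partial_t$. The natural map $\mathrm{dR}\to\mathrm{dR}_{R_0/A}$ is the projection to $D$.

We first reduce to a computation in $H^d_x(D)$. The fiber of $L^i\to L^i_{R_0/A}$ is filtered by the complexes $\Omega^j_A\otimes_A L^{i-j}_{R_0/A}$ for $j\ge1$. Each of these is a free $R_0$-module placed in degree $j-i$. Hence $L^i[-i]\to L^i_{R_0/A}[-i]$ is injective on $H^d_x$.

This remains true after composing with the base change along the faithfully flat Frobenius of $A$. So $\mathrm{dR}\to D$ is injective on $H^d_x$ of the graded pieces of both filtrations. By dévissage, the maps
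$$H^d_x(\mathrm{dR}/\mathrm{Fil}_k)\to H^d_x(D/\mathrm{Fil}_k),\qquad H^d_x(\mathrm{dR}/\mathrm{Fil}_H^{k+1})\to H^d_x(D/\mathrm{Fil}_H^{k+1})$$
are injective.

Put $H=H^n_{\mathfrak n}(A)$. The complex $R\Gamma_x(D)$ is concentrated in degree $d$, where it is the kernel of $t-f$ on $H\langle t\rangle=H\otimes_AA\langle t\rangle$. The quotients $D/\mathrm{Fil}_k$ and $D/\mathrm{Fil}_H^{k+1}$ have analogous descriptions. Consequently, the kernel in Definition 2.3 is the set $\mathcal K$ of $y=\sum y_i\gamma_i(t)\in H\langle t\rangle$ such that
$$(t-f)y=0,\qquad\nabla y=0,\qquad y_i=0\ \text{ unless }k<i<p(k+1).$$

The set $\mathcal K$ is stable under multiplication by the $x_i^p$. If it is nonzero, it therefore contains a nonzero element killed by all the $x_i^p$. The elements of $H$ killed by all the $x_i^p$ form the module $\bar A\cdot[1/(x_1\cdots x_n)^p]$, whose generator is horizontal. We may thus solve the equations in $\bar A\langle t\rangle$.

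The elements
$$w_N=\sum_{i=0}^N(-1)^{N-i}f^{[N-i]}\gamma_i(t)$$
form an $\bar A$-basis of $\bar A\langle t\rangle$. By Lemma 2.5(1), they satisfy $\nabla w_N=0$ and $(t-f)w_N=(N+1)w_{N+1}$. The only horizontal elements of $\bar A$ are the constants. Hence the solutions of the first two equations which have $t$-degree less than $p(k+1)$ are the $\kappa$-linear combinations of the $w_{pj+p-1}$ for $0\le j\le k$.

Suppose that $f^{[(k+1)(p-1)]}=0$. Then $f^{[M]}=0$ for all larger $M$, so $w_{pk+p-1}$ gives a nonzero element of $\mathcal K$.

Suppose instead that $f^{[(k+1)(p-1)]}\ne0$. Let $y=\sum_{j\le J}\lambda_jw_{pj+p-1}$ with $J\le k$ and $\lambda_J\neq0$. The coefficient of $\gamma_J(t)$ in $y$ is
$$\sum_{j\le J}\pm\lambda_jf^{[pj+p-1-J]}.$$
Its last term is $\pm\lambda_Jf^{[(J+1)(p-1)]}$, so it is nonzero by Lemma 2.5(2). Thus $y\notin\mathcal K$, and $\mathcal K=0$. ∎

## 3. Frobenius on local prismatic cohomology

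This section proves the main estimate, Theorem 3.4. We fix a flat lci $V$-algebra $R$ of finite type and pure relative dimension $d$. We put $X=\operatorname{Spec}R$ and $R_0=R\otimes_V\kappa$, and fix a closed point $x\in X_\kappa$, with maximal ideal $\mathfrak m\subset R$.

### 3.1. Recollections

Let $(\mathfrak S,(E))$ be a Breuil–Kisin prism for $V$. Thus $\mathfrak S=W(\kappa)[[u]]$, the Frobenius satisfies $\varphi(u)=u^p$, and $E$ is an Eisenstein polynomial with $\mathfrak S/E=V$.

For $e\ge0$, the ring $V_e=\mathfrak S/\varphi^e(E)$ is a discrete valuation ring with uniformizer $u$ and residue field $\kappa$. For $e\ge1$, the image of $E$ in $V_e$ has valuation $p^{-e}$. The $p$-completed colimit $V_\infty$ of the $V_e$ along $\varphi$ is perfectoid.

Let $\Delta_B$ be the derived prismatic cohomology of a $V$-algebra $B$ relative to $\mathfrak S$, and let $\bar\Delta_B=\Delta_B/E$. We trivialize Breuil–Kisin twists by $E$. The following statements are functorial in $B$, and all the complexes in them are Zariski sheaves.

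**(P1)** [BS, §7.2]. The complex $\bar\Delta_B$ has a $B$-linear conjugate filtration $\mathrm{Fil}_\bullet$, which is exhaustive after $p$-completion. Its graded pieces are $(L^i_{B/V})^\wedge_p[-i]$.

**(P2)** [BS, §15], [BL, §5.1]. The Nygaard filtration consists of $\mathfrak S$-complexes $\mathcal N^j$, with $\mathcal N^0=\varphi^*\Delta_B$, and of maps
$$\iota\colon\mathcal N^{j+1}\to\mathcal N^j,\qquad s\colon\mathcal N^j\to\mathcal N^{j+1},\qquad\varphi_j\colon\mathcal N^j\to\Delta_B.$$
They satisfy $\iota s=E$ and $\varphi_{j+1}s=\varphi_j$, and $\varphi_0$ is the linearized Frobenius. There is a map of cofiber sequences
$$\begin{array}{ccccc}\mathcal N^{j+1}&\xrightarrow{\ \iota\ }&\mathcal N^j&\longrightarrow&\mathrm{Fil}_j\bar\Delta_B\\ \downarrow{\scriptstyle\varphi_{j+1}}&&\downarrow{\scriptstyle\varphi_j}&&\downarrow\\ \Delta_B&\xrightarrow{\ E\ }&\Delta_B&\longrightarrow&\bar\Delta_B\end{array}\tag{3.1}$$
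whose right vertical arrow is the canonical $V$-linear map.

**(P3)** [BL, §5.2]. There is an equivalence $\mathcal N^0/E\simeq(\mathrm{dR}_{B/V})^\wedge_p$. The resulting map out of $\mathcal N^0$ refines to a map from the Nygaard filtration to the Hodge filtration.

**(P4)** [BS, Def 8.2 and Cor 8.11]. For $B$ of finite type, the $p$-completed colimit $\mathcal P(B)$ of the $\Delta_B\otimes_{\mathfrak S}V_e$ along the Frobenius is the perfectoidization of $B\widehat\otimes_VV_\infty$. It is the arc-cohomology of the structure sheaf of $\operatorname{Spf}(B\widehat\otimes_VV_\infty)$. Proper surjections give arc-covers, so $\mathcal P$ satisfies descent for proper hypercoverings.

By (P3), we have
$$\varphi^*(\bar\Delta_B\otimes_V\kappa)\simeq\mathrm{dR}_{(B\otimes_V\kappa)/\kappa}.\tag{3.2}$$
This equivalence identifies the two conjugate filtrations. Indeed, both commute with sifted colimits, and both are the canonical truncations when $B$ is a polynomial algebra.

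### 3.2. Orders and leading terms

Call an $\mathfrak S$-complex $Q$ *admissible* if $Q\otimes_{\mathfrak S}\kappa\in D^{\ge d}$. In that case $Q\otimes_{\mathfrak S}M\in D^{\ge d}$ for every module $M$ which is a union of submodules of finite length. The functor
$$Q(M):=H^d(Q\otimes_{\mathfrak S}M)$$
is therefore left exact on such modules.

Let $M_e=V_e[1/p]/V_e$, and embed $\kappa$ in $M_e$ by $1\mapsto u^{-1}$. Then $Q(M_e)$ is a torsion $V_e$-module, and its $u$-torsion is $Q(\kappa)$. For $0\ne y\in Q(M_e)$, let $m$ be minimal with $u^my=0$. We define the *order* and the *leading term* of $y$ by
$$\ell(y)=v(u^m),\qquad\bar y=u^{m-1}y\in Q(\kappa)\smallsetminus\{0\},$$
and we set $\ell(0)=0$. For a map $h$ of admissible complexes, we have $\ell(hy)\le\ell(y)$ and
$$h\bar y\ne0\ \Longrightarrow\ \ell(hy)=\ell(y)\ \text{ and }\ \overline{hy}=h\bar y.\tag{3.3}$$

We apply these definitions to
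$$P=R\Gamma_x(\Delta),\qquad N^j=R\Gamma_x(\mathcal N^j).$$
We also put $C_j=R\Gamma_x(\mathrm{Fil}_j\bar\Delta)$ and $\bar C_j=H^d(C_j\otimes_V\kappa)$.

By (P1) and Lemma 2.1(1), the complex $P$ is admissible, each $C_j\otimes_V\kappa$ lies in $D^{\ge d}$, and the $\bar C_j$ form an increasing filtration of $P(\kappa)$. By (3.2), $N^0$ is admissible and $N^0(\kappa)=H^d_x(\mathrm{dR}_{R_0/\kappa})$. The semilinear bijection
$$\sigma\colon P(\kappa)\longrightarrow\varphi^*P(\kappa)=N^0(\kappa)$$
takes $\bar C_j$ onto $H^d_x(\mathrm{Fil}_j\mathrm{dR}_{R_0/\kappa})$.

**Lemma 3.1.** *Every $N^j$ is admissible. The map $\varphi_{j+1}$ sends the kernel of $\iota\colon N^{j+1}(\kappa)\to N^j(\kappa)$ isomorphically onto $\bar C_j$.*

*Proof.* The complex $V\otimes_{\mathfrak S}\kappa$ has cohomology $\kappa$ in degrees $-1$ and $0$. So, for a $V$-complex $C$ with $C\otimes_V\kappa\in D^{\ge d}$, we have $C\otimes_{\mathfrak S}\kappa\in D^{\ge d-1}$ and a natural isomorphism
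$$H^{d-1}(C\otimes_{\mathfrak S}\kappa)\cong H^d(C\otimes_V\kappa).$$

Apply $R\Gamma_x(-)\otimes_{\mathfrak S}\kappa$ to (3.1). The top row shows, by induction on $j$, that $N^{j+1}$ is admissible. We then get a map of exact sequences
$$\begin{array}{ccccccc}0&\to&\bar C_j&\to&N^{j+1}(\kappa)&\xrightarrow{\ \iota\ }&N^j(\kappa)\\&&\downarrow&&\downarrow{\scriptstyle\varphi_{j+1}}&&\downarrow\\0&\to&P(\kappa)&\xrightarrow{\ \sim\ }&P(\kappa)&\xrightarrow{\ 0\ }&P(\kappa).\end{array}$$
The left vertical arrow is the inclusion. The lower left arrow is the identity up to sign, because the connecting map identifies $H^{-1}(V\otimes_{\mathfrak S}\kappa)$ with $\kappa$. The result follows. ∎

The next lemma is the key step. It does not use transversality.

**Lemma 3.2.** *Let $e\ge1$, and let $y\in N^0(M_e)$ have order greater than $(k+1)p^{-e}$. Suppose that $\bar y$ has nonzero image in $H^d_x(\mathrm{dR}_{R_0/\kappa}/\mathrm{Fil}_H^{k+1})$. Then*
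$$\ell(\varphi_0y)\ge\ell(y)-(k+1)p^{-e},$$
*and the leading term of $\varphi_0y$ lies in $\bar C_k$.*

*Proof.* Put $y_j=s^jy\in N^j(M_e)$. We have $\iota y_{j+1}=Ey_j$, and $E$ has valuation $p^{-e}$ in $V_e$. Hence $\ell(y_{j+1})\ge\ell(y_j)-p^{-e}$. In particular, $Ey_j$ and $y_{j+1}$ are nonzero for $j\le k$.

Suppose that $\iota\bar y_{j+1}\ne0$ for every $0\le j\le k$. By (3.3), $\iota\bar y_{j+1}$ is the leading term of $Ey_j$, which is a nonzero scalar multiple of $\bar y_j$. It follows that $\bar y$ lies in the image of $\iota^{k+1}\colon N^{k+1}(\kappa)\to N^0(\kappa)$. By (P3), this image vanishes modulo $\mathrm{Fil}_H^{k+1}$, contrary to the hypothesis.

So $\iota\bar y_{j+1}=0$ for some $j\le k$. By Lemma 3.1, $\varphi_{j+1}\bar y_{j+1}$ is a nonzero element of $\bar C_j$. Since $\varphi_0y=\varphi_{j+1}y_{j+1}$, (3.3) shows that this element is the leading term of $\varphi_0y$, and that
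$$\ell(\varphi_0y)=\ell(y_{j+1})\ge\ell(y)-(j+1)p^{-e}.\qquad∎$$

### 3.3. Iterating the Frobenius

The map $\varphi\colon\mathfrak S\to\mathfrak S$ is finite free, and $\varphi^*M_e=M_{e+1}$. Thus $N^0(M_{e+1})=P(M_e)\otimes_{V_e}V_{e+1}$, and the Frobenius of $\Delta$ induces the composite
$$\Phi\colon P(M_e)\xrightarrow{\ y\mapsto y\otimes1\ }N^0(M_{e+1})\xrightarrow{\ \varphi_0\ }P(M_{e+1}).$$
The element $y\otimes1$ has order $\ell(y)$. Its leading term is $\sigma(\bar y)$, because $u^{p-1}\varphi(u^{-1})=u^{-1}$. From Lemma 3.2 and Definition 2.3 we get the following.

**Corollary 3.3.** *Suppose that $R_0$ is $k$-transversal at $x$. Let $y\in P(M_e)$ satisfy $\bar y\in\bar C_k$ and $\ell(y)>(k+1)p^{-e-1}$. Then $\ell(\Phi y)\ge\ell(y)-(k+1)p^{-e-1}$ and $\overline{\Phi y}\in\bar C_k$.*

For a sheaf $\mathcal F$ of $V$-complexes on $X$, put
$$\mathsf H^q(\mathcal F)=H^{q-1}(R\Gamma_x(\mathcal F)\otimes_VK/V).$$
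If $\mathcal F$ is the $p$-completion of an $R$-complex $G$, then $\mathsf H^q(\mathcal F)=H^q_{\mathfrak m}(G)$, since $p\in\mathfrak m$.

**Theorem 3.4.** *Suppose that $R_0$ is $k$-transversal at $x$, and let $i\le k$. Then the kernel of*
$$\mathsf H^{d+1}(\mathrm{Fil}_i\bar\Delta)\longrightarrow\mathsf H^{d+1}(\mathcal P)$$
*is killed by every element of $V$ of valuation at least $(k+1)/(p-1)$.*

*Proof.* The target is the colimit of the $P(M_e)$ along $\Phi$. The map from the source to $P(M_0)$ is the inclusion $\bar C_i\subseteq P(\kappa)$ on $u$-torsion. It is therefore injective, and every nonzero element $y$ of its image has $\bar y\in\bar C_k$.

Suppose that $\ell(y)>(k+1)/(p-1)=(k+1)\sum_{e\ge1}p^{-e}$. By Corollary 3.3 and induction on $e$, the element $\Phi^ey$ has leading term in $\bar C_k$ and order greater than $(k+1)\sum_{e'>e}p^{-e'}$. So $\Phi^e y$ is nonzero for all $e$. ∎

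## 4. The generic fiber

We now convert Theorem 3.4 into a statement on Du Bois complexes. We first show that, for an lci, the $k$-Du Bois property can be tested in one cohomological degree.

### 4.1. A criterion in characteristic zero

The following lemma is a consequence of the results of Kovács–Schwede [KS] and Mustață–Popa [MP].

**Lemma 4.1.** *Let $Z$ be a reduced lci variety over a field of characteristic $0$, and let $i\ge0$. If $i\ge1$, suppose that $Z$ is $(i-1)$-Du Bois and that its singular locus has codimension at least $i+2$. If*
$$\mathcal Ext^i(\underline\Omega^i_Z,\mathcal O_Z)\longrightarrow\mathcal Ext^i(\Omega^i_Z,\mathcal O_Z)$$
*is surjective, then $Z$ is $i$-Du Bois.*

*Proof.* We may work locally over $\mathbb C$. Put $\mathbb D=R\mathcal Hom(-,\omega_Z)$, where $\omega_Z$ is invertible. For $i=0$, the map $\mathbb D\underline\Omega^0_Z\to\omega_Z$ is injective on cohomology [KS, Thm 3.3], and the claim follows.

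Let $i\ge1$. Embed $Z$ with codimension $r$ and ideal $\mathcal I$ in a smooth variety $S$ of dimension $n$. The $\mathcal D_S$-module $\mathcal M=\mathcal H^r_Z(\mathcal O_S)$ has a Hodge filtration $F_\bullet$. It also has the order filtration $O_\bullet$, where $O_j$ is the subsheaf killed by $\mathcal I^{j+1}$. We use the following results from [MP, Thm F and its proof].

- We have $F_j\subseteq O_j$, with equality off the singular locus of $Z$.
- Since $Z$ is $(i-1)$-Du Bois, we have $F_j=O_j$ for $j<i$.
- We have $\mathbb D\underline\Omega^i_Z\simeq\mathrm{Gr}^F_{i-n}\mathrm{DR}_S(\mathcal M)[-i]$, a complex in degrees $0,\dots,i$.

Let $\nu=(\mathcal I/\mathcal I^2)^\vee$. The complex $\mathrm{Gr}^O_{i-n}\mathrm{DR}_S(\mathcal M)[-i]$ is the Koszul complex of $T_S|_Z\to\nu$, with the term $\bigwedge^{i-j}T_S|_Z\otimes\mathrm{Sym}^j\nu\otimes\omega_Z$ in degree $j$. It therefore represents $\mathbb DL^i_Z$, which is $\mathbb D\Omega^i_Z$ by Lemma 2.1(2).

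The inclusion $F_\bullet\subseteq O_\bullet$ thus gives a map $\mathbb D\underline\Omega^i_Z\to\mathbb D\Omega^i_Z$. Its cone is the sheaf $\omega_S\otimes O_i/F_i$, placed in degree $i$.

Let $b'\colon\Omega^i_Z\to\underline\Omega^i_Z$ be the dual of this map, and let $b$ be the canonical map. Both are determined by the induced maps to $\mathcal H^0(\underline\Omega^i_Z)$, which is torsion-free [HJ]. Both are isomorphisms on the smooth locus. Since $\Omega^i_Z$ is reflexive, $b$ and $b'$ differ by an automorphism of $\Omega^i_Z$.

The cone of $\mathbb Db$ is therefore concentrated in degree $i$. As $\mathbb D\underline\Omega^i_Z\in D^{\le i}$, that cone is the cokernel of $\mathcal H^i(\mathbb Db)$, which vanishes by hypothesis. ∎

### 4.2. Descent along a hypercovering

We return to the notation of Section 3.

**Proposition 4.2.** *Suppose that $R_0$ is $k$-transversal at $x$. Let $i\le k$, and suppose that $L^j_{X_K/K}\to\underline\Omega^j_{X_K}$ is an equivalence for all $j<i$. Then, after shrinking $X$ around $x$, the map*
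$$\mathcal Ext^i(\underline\Omega^i_{X_K},\mathcal O_{X_K})\longrightarrow\mathcal Ext^i(L^i_{X_K/K},\mathcal O_{X_K})$$
*is surjective.*

*Proof.* By de Jong's theorems [dJ, Thms 4.1 and 6.5], every separated $V$-scheme of finite type admits a proper surjection from a regular scheme. So there is a proper hypercovering $Y_\bullet\to X$ with regular terms. We allow components which lie in the special fiber.

Each $Y_m$ is lci over $V$, so $L^j_{Y_m/V}\in D^{\ge-j}$. Hence
$$G_j=\operatorname{Tot}R\Gamma(Y_\bullet,L^j_{Y_\bullet/V})$$
lies in $D^+_{\mathrm{coh}}(R)$, and its formation commutes with localization. The generic fiber of $Y_\bullet$ is a smooth proper hypercovering of $X_K$. Thus $G_j[1/p]$ computes $\underline\Omega^j_{X_K}$; see [HJ, §7].

Let $\mathcal G$ be the sheaf $U\mapsto\operatorname{Tot}R\Gamma(Y_\bullet\times_XU,\mathrm{Fil}_i\bar\Delta)$ on $X$. By (P4), the canonical map to $\mathcal P$ factors as
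$$\mathrm{Fil}_i\bar\Delta\longrightarrow\mathcal G\longrightarrow\mathcal P.$$
Let $\mathcal Q$ be the fiber of the first arrow. By Theorem 3.4, the image of
$$\mathsf H^{d+1}(\mathcal Q)\longrightarrow\mathsf H^{d+1}(\mathrm{Fil}_i\bar\Delta)\tag{4.1}$$
is killed by $p^{k+1}$.

By (P1), $\mathcal Q$ has a finite filtration with graded pieces $(Q_j)^\wedge_p[-j]$ for $0\le j\le i$, where
$$Q_j=\operatorname{fib}(L^j_{R/V}\to G_j)\in D^+_{\mathrm{coh}}(R).$$
For $j<i$, we have $Q_j[1/p]=0$ by hypothesis, so each $H^q_{\mathfrak m}(Q_j)$ is killed by a power of $p$. The cokernel of $\mathsf H^{d+1}(\mathcal Q)\to H^{d+1-i}_{\mathfrak m}(Q_i)$ is therefore killed by a power of $p$.

Project (4.1) to the $i$-th graded pieces. We find that the image of $H^{d+1-i}_{\mathfrak m}(Q_i)$ in $H^{d+1-i}_{\mathfrak m}(L^i_{R/V})$ is killed by a power of $p$. This image is the kernel of
$$H^{d+1-i}_{\mathfrak m}(L^i_{R/V})\longrightarrow H^{d+1-i}_{\mathfrak m}(G_i).$$

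The ring $R_{\mathfrak m}$ is Gorenstein of dimension $d+1$. By local duality, the cokernel of
$$\operatorname{Ext}^i_R(G_i,R)\longrightarrow\operatorname{Ext}^i_R(L^i_{R/V},R)$$
is killed by a power of $p$ at $\mathfrak m$, and hence in a neighborhood of $x$. Since $R$ has finite injective dimension, these $\operatorname{Ext}$ modules are finitely generated and commute with localization. Inverting $p$ gives the result. ∎

### 4.3. The main theorem

**Theorem 4.3.** *Let $X$ be a flat $V$-scheme of finite type, and let $x\in X_\kappa$ be a closed point at which $X_\kappa$ is lci. Assume one of the following conditions:*

1. *$X_\kappa$ is $k$-$F$-injective at $x$;*
2. *$k\ge1$, $X_\kappa$ is $k$-transversal at $x$, and the singular locus of $X_K$ has codimension at least $k+2$.*

*Then $U_K$ is $k$-Du Bois for some open neighborhood $U$ of $x$.*

*Proof.* After shrinking, $X$ is affine and lci over $V$, of pure relative dimension $d$.

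In case (1), $X_\kappa$ is $k$-transversal at $x$ by Proposition 2.4. Near $x$, its singular locus has codimension at least $k+2$ if $k\ge1$, by Lemma 2.1(3). It has codimension at least $1$ if $k=0$, since $F$-injective rings are reduced. By semicontinuity of fiber dimension, applied to the non-smooth locus of $X\to\operatorname{Spec}V$, the same bounds hold for $X_K$ after shrinking.

In both cases, $X_K$ is therefore reduced, and $L^i_{X_K/K}\simeq\Omega^i_{X_K}$ for $i\le k$ by Lemma 2.1(2). Now apply Proposition 4.2 and Lemma 4.1 successively for $i=0,\dots,k$. ∎

**Corollary 4.4.** *Let $Z$ be an lci variety over a field of characteristic $0$, with a model $\mathcal Z$ over a finitely generated subring $\Lambda$ of that field. If $\mathcal Z_\lambda$ is $k$-$F$-injective for a dense set of closed points $\lambda\in\operatorname{Spec}\Lambda$, then $Z$ is $k$-Du Bois.*

*Proof.* The Du Bois complex commutes with extension of the base field. Let $\mathcal W\subseteq\mathcal Z$ be the closure of the locus where the generic fiber is not $k$-Du Bois, and suppose that $\mathcal W$ is nonempty. After localizing $\Lambda$, we may assume that $\Lambda$ is smooth over $\mathbb Z$, that $\mathcal Z$ is flat and lci over $\Lambda$, and that $\mathcal W$ is faithfully flat over $\Lambda$.

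Choose $\lambda$ in the given set, and let $V$ be the ring of Witt vectors of its residue field. Send étale coordinates at $\lambda$ to algebraically independent lifts in $V$ of their residues. By Hensel's lemma, this gives an embedding $\Lambda\hookrightarrow V$ centered at $\lambda$.

By flatness, any closed point of $\mathcal W_\lambda$ is a specialization of a point of $\mathcal W_K$. This contradicts Theorem 4.3 for $\mathcal Z_V$. ∎

## 5. Applications

We combine the preceding results with Proposition 2.6, first in mixed characteristic and then in characteristic $p$.

### 5.1. Minimal exponents

**Theorem 5.1.** *Let $f\in(x_1,\dots,x_n)^2\subset V[x_1,\dots,x_n]$ and $N\ge1$. If $f^{[N]}\ne0$, then the minimal exponent of $f$ at the origin of $\mathbb A^n_K$ is at least $N/(p-1)$.*

*Proof.* Choose $M\ge0$ such that $p-1$ divides $N+M$, with $M=0$ if $p=2$. For $r\ge2$, put
$$g=f+\sum_{i=1}^My_i^{p-1}+\sum_{j=1}^rz_jw_j,\qquad k+1=\frac{N+M}{p-1}+r.$$
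The series (2.1) for $g$ is the product of the series for its summands. In $g^{[(k+1)(p-1)]}$, the coefficient of $\prod_iy_i^{p-1}\prod_j(z_jw_j)^{p-1}$ is therefore $f^{[N]}/((p-1)!)^r$, which is nonzero. By Proposition 2.6, the special fiber of $X=\{g=0\}$ is $k$-transversal at the origin.

The singular locus of $X_K$ lies in $\{z=w=0\}$, so it has codimension at least $2r-1$. For large $r$, this is at least $k+2$. By Theorem 4.3, $X_K$ is $k$-Du Bois at the origin, and hence $\widetilde\alpha_0(g)\ge k+1$ by [JKSY].

The minimal exponent is additive for sums of functions in disjoint sets of variables [Sai]. Thus
$$\widetilde\alpha_0(g)=\widetilde\alpha_0(f)+\frac M{p-1}+r,$$
and the result follows. ∎

**Example 5.2.** Let $f\in\mathbb Z[x_1,\dots,x_n]$ vanish to order at least $2$ at the origin. Consider the hypergraph whose edges are the supports of the squarefree monomials of $f$ with odd coefficient. Suppose that some set of vertices has an odd number of partitions into $N$ edges. Theorem 5.1 for $p=2$ then gives $\widetilde\alpha_0(f)\ge N$, whatever the remaining coefficients of $f$ are.

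Read in the other direction, the theorem gives congruences. For every prime $p$ and every $N>(p-1)\widetilde\alpha_0(f)$, each monomial of $f^N/N!$ with all exponents less than $p$ has a coefficient divisible by $p$.

### 5.2. Frobenius liftable singularities

A $\kappa$-scheme is *Frobenius liftable* if it has a flat lift to $W_2(\kappa)$ which carries a lift of the Frobenius. Frobenius liftable complete intersections were studied in [Zda], and their relation to higher $F$-injectivity in [KW1].

**Theorem 5.3.** *Let $\kappa$ be algebraically closed, and let $Z\subset\mathbb A^{d+1}_\kappa$ be a hypersurface with an isolated singular point $x$, where $d\ge3$. If a neighborhood of $x$ in $Z$ is Frobenius liftable, then $d=3$ and*
$$\widehat{\mathcal O}_{Z,x}\cong\kappa[[x_1,x_2,x_3,x_4]]/(x_1x_2-x_3x_4).$$

*Proof.* On the smooth locus of that neighborhood, the lifted Frobenius gives $\mathcal O$-linear maps $\xi\colon\Omega^j\to F_*\Omega^j$. They take values in closed forms and satisfy $C\xi=\mathrm{id}$, where $C$ is the Cartier operator [DI]. Define $\rho\colon F_*\Omega^i\to\Omega^i$ on the smooth locus by
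$$\rho(\alpha)\wedge\beta=C(\alpha\wedge\xi(\beta))\qquad\text{for }\beta\in\Omega^{d-i}.$$
The map $\rho$ kills exact forms and agrees with $C$ on closed forms. It therefore induces a left inverse of $C^{-1}$.

For $i\le d-2$, the sheaf $\Omega^i_Z$ is reflexive near $x$ by Lemma 2.1(2), so this left inverse extends across $x$. Hence $Z$ is $(d-2)$-$F$-injective at $x$.

Place $x$ at the origin, and let $f$ be an equation of $Z$. By Propositions 2.4 and 2.6, we have $f^{[(d-1)(p-1)]}\ne0$. This element has order at least $2(d-1)(p-1)$, whereas $\bar A$ vanishes in degrees above $(d+1)(p-1)$. So $2(d-1)\le d+1$, which forces $d=3$. Comparing degrees again, the quadratic part $q$ of $f$ satisfies $q^{[2(p-1)]}\neq0$.

The last conclusion holds in every system of linear coordinates. Since $q^{[2(p-1)]}$ is a multiple of $(x_1x_2x_3x_4)^{p-1}$, the form $q$ cannot be written in fewer than four variables. Over an algebraically closed field of any characteristic, such a form in four variables is equivalent to $x_1x_2-x_3x_4$. Its partial derivatives generate the maximal ideal, so the terms of higher order in $f$ can be removed by a formal change of coordinates. ∎
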